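\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CAT}{\mathrm{CAT}(-1)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}

\newtheorem{proposition}{Proposition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\title[Unique products, diffuseness and curvature]{Unique products in groups:
Unique continuation, diffuseness and negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
We study groups on which no elliptic difference operator annihilates a
nonzero finitely supported function. These are the groups with the unique
product property. We construct a hyperbolic group which has this property
but is not diffuse, answering a question left open by Bowditch. We also show
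that the two properties coincide for amenable groups, and that torsion-free
$C'(\lambda)$ groups need not have unique products, however small $\lambda$ is.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Beginning with Higman \cite{Hig}, the standard way to exclude zero divisors
and nontrivial units in a group ring has been to find, in the product of two
finite supports, an element with only one factorization. A group in which this
is always possible has the \emph{unique product property}. Rips and Segev
\cite{RS} and Promislow \cite{Pro} showed that torsion-free groups may fail to
have it. Gardam's counterexample to the unit conjecture \cite{Gar} lives on
Promislow's group.

\medskip

In practice, the property is verified by way of a stronger one. Bowditch
\cite{Bow} introduced \emph{diffuse} groups, in which every finite set has an
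extreme point, and observed that
\begin{equation}\label{chain}
\text{left-orderable}\ \Longrightarrow\ \text{diffuse}\ \Longrightarrow\
\text{unique products}.
\end{equation}
Delzant \cite{Del} had obtained unique products for groups acting with large
displacement on a Gromov hyperbolic space. Bowditch proved diffuseness for the
fundamental groups of hyperbolic manifolds with injectivity radius greater than
$\log(1+\sqrt2)$.

Later, Kionke and Raimbault \cite{KR} found closed hyperbolic $3$-manifolds with
non-diffuse fundamental group, and in an appendix to their paper Dunfield showed
that the first implication in \eqref{chain} is strict. Whether the second one
is strict was left open in \cite{Bow} and is asked in \cite{KR}; see also
\cite{Nav}.

For amenable groups the first implication can be reversed, by a theorem of
Linnell and Witte Morris \cite{LW}. This left the question whether amenable
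groups with unique products are left-orderable \cite{LW,Nav}.

\smallskip

Our reading of the problem comes from spectral theory. The unique product property says that
elliptic difference operators have no finitely supported solutions
(Proposition \ref{link}). Klassert, Lenz, Peyerimhoff and Stollmann \cite{KLPS}
proved a statement of this kind for nonpositively curved plane tessellations by
inspecting the outermost layer of a support. There, curvature produces an
equation which involves a single point of the support, except in one rigid
borderline configuration. That configuration is ruled out because it would have
to reproduce itself layer after layer.

A similar pattern appears for pairs of points in a $\CAT$ space. The borderline
configuration is now a square, and it occurs exactly at Bowditch's constant.
Excluding it gives unique products slightly below this constant, where
diffuseness can fail.

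\smallskip

\textbf{Result 1} \textit{There is a torsion-free hyperbolic group which has
the unique product property and is not diffuse.}

\medskip

A second argument in \cite{KLPS} shows that curvature of one sign which recurs
with positive density is incompatible with slow growth. Combined with a peeling
of finite sets, a similar count shows that Result 1 has no amenable counterpart.

\smallskip

\textbf{Result 2} \textit{Every amenable group with the unique product property
is diffuse, and hence left-orderable.}

\medskip

Finally, one may ask whether strong curvature hypotheses on a presentation are
enough by themselves. Ivanov \cite[Problem 11.40]{Kou} asked whether torsion-free
$C'(\lambda)$ groups have unique products when $\lambda$ is small. Steenbock
\cite{Ste} gave counterexamples under a graphical small cancellation condition,
which is weaker than the classical one. A comparison of the vertex types along
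two relators settles the classical case.

\smallskip

\textbf{Result 3} \textit{For every $\lambda>0$ there is a torsion-free
two-relator $C'(\lambda)$ group without the unique product property.}

\medskip

We know of no earlier answer to these three questions, although very recent
preprints may have escaped us.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We fix the terminology and then state the results precisely. Throughout, $G$ is
a group. The \emph{link} of a point $a$ in a set $A\subset G$ is
\[
\lk_A(a):=\{g\in G\setminus\{1\} \mid ag\in A\}.
\]

\begin{definition}
The group $G$ has the \emph{unique product property} if for all nonempty finite
$A,B\subset G$ some element of $AB$ has exactly one representation $ab$ with
$a\in A$, $b\in B$.

A point $a\in A$ is \emph{extreme} if there is no $g$ with
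$g,g^{-1}\in\lk_A(a)$. The group $G$ is \emph{diffuse} if every nonempty finite
subset has an extreme point.
\end{definition}

Bowditch originally required two extreme points in every finite set with more
than one element. The two definitions are equivalent \cite{LW}.

By analogy with \cite{KLPS}, we call an operator on functions $f:G\to\CC$
\emph{elliptic} if it has the form
\[
Lf(x)=\sum_{b\in B}c(x,b)\,f(xb^{-1}),
\]
where $B\subset G$ is finite and nonempty and all coefficients $c(x,b)$ are
nonzero.

\begin{proposition}\label{link}
The following are equivalent.
\begin{enumerate}
\item[i)] $G$ has the unique product property.
\item[ii)] For all nonempty finite $A,C\subset G$ there are $a\in A$ and
$c\in C$ with $\lk_A(a)\cap\lk_C(c)=\emptyset$.
\item[iii)] No elliptic operator annihilates a nonzero finitely supported
function.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $ac^{-1}=a'c'^{-1}$ if and only if $a^{-1}a'=c^{-1}c'$. With $B=C^{-1}$
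this shows that i) and ii) are equivalent.

If $f$ has support $A$ and $x=ab$ is a unique product, then
$Lf(x)=c(x,b)f(a)\neq0$. Conversely, suppose that every $x\in AB$ has at least
two representations. For each such $x$ choose nonzero numbers $c(x,b)$ whose sum
over the $b$ with $xb^{-1}\in A$ is zero, and set all other coefficients equal
to $1$. Then $L$ annihilates the indicator function of $A$.
\end{proof}

Here is the main result.

\begin{theorem}\label{main}
There is a finite, locally $\CAT$ square complex whose fundamental group has
the unique product property and is not diffuse.
\end{theorem}

Such a group is torsion-free and hyperbolic. The unique product property will
come from the following criterion. Note that Bowditch's bound on the injectivity
radius corresponds to the displacement $2\log(1+\sqrt2)$, whose hyperbolic cosine
is $3$.

\begin{theorem}\label{criterion}
For every $c>0$ there is an $\eps>0$ with the following property. Let $G$ act by
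isometries on a $\CAT$ space $(Y,d)$, and assume:
\begin{enumerate}
\item[(H1)] $\cosh d(y,gy)\ge 3-\eps$ for all $y\in Y$ and all $g\neq1$.
\item[(H2)] If $g,h\neq1$ and some $y\in Y$ satisfies both
$\cosh d(y,gy)\le 3+c$ and $\cosh d(y,hy)\le 3+c$, then $h\in\{g,g^{-1}\}$.
\end{enumerate}
Then $G$ has the unique product property.
\end{theorem}

Recall that a group is \emph{locally indicable} if each of its nontrivial
finitely generated subgroups maps onto $\Z$.

\begin{theorem}\label{amenable}
For an amenable group, the unique product property, diffuseness,
left-orderability and local indicability are equivalent.
\end{theorem}

In particular, no nontrivial finitely generated amenable group with finite
abelianization has unique products. Promislow's theorem \cite{Pro} is one
instance of this.

\begin{theorem}\label{small}
Let $0<\lambda\le 1/8$ and let $n\ge4/\lambda$ be an integer. Then
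\[
G=\langle\, x,y \mid xyx^2y\cdots x^ny,\ \ x^{-1}yx^{-2}y\cdots x^{-n}y\,\rangle
\]
is a $C'(\lambda)$ presentation of a torsion-free group without the unique
product property.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometry of outermost pairs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section collects the comparison inequalities that we need and identifies
the borderline configuration. Our reference for $\CAT$ spaces is \cite{BH}.

\medskip

Let $(Y,d)$ be a $\CAT$ space and write
\[
K(x,y):=\cosh d(x,y).
\]
For a point $z$ on a geodesic segment $[p,q]$ with $p\neq q$, put
\[
\alpha:=\frac{\sinh d(z,q)}{\sinh d(p,q)},\qquad
\beta:=\frac{\sinh d(z,p)}{\sinh d(p,q)}.
\]
In the hyperboloid model of the hyperbolic plane one has $z=\alpha p+\beta q$.
Therefore
\begin{equation}\label{norm}
\alpha^2+\beta^2+2\alpha\beta K(p,q)=1,
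\end{equation}
and the $\CAT$ inequality reads
\begin{equation}\label{convex}
K(y,z)\le\alpha K(y,p)+\beta K(y,q)\qquad\text{for all }y\in Y.
\end{equation}
In particular, the midpoint $n$ of a segment $[x,x']$ satisfies
\begin{equation}\label{mid}
K(y,n)\le\frac{K(y,x)+K(y,x')}{2\cosh\big(d(x,x')/2\big)}.
\end{equation}

The next estimate is standard, and we include its short proof.

\begin{lemma}\label{offaxis}
Let the isometry $g$ translate a geodesic line by $\ell>0$, and let $y$ be at
distance $r$ from this line. Then
\[
K(y,gy)\ge\cosh\ell+(\cosh\ell-1)\sinh^2r.
\]
\end{lemma}

\begin{proof}
We may assume $r>0$. Let $y_0$ be the projection of $y$ to the line and let
$T:=d(y,gy_0)$. The angle of the triangle $(y,y_0,gy_0)$ at $y_0$ is at least
$\pi/2$, so $\cosh T\ge\cosh r\cosh\ell$. Let $\varphi$ be the comparison angle
of this triangle at $gy_0$. Then $\varphi\le\pi/2$, and the law of sines gives
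$\sinh T\sin\varphi\le\sinh r$.

The angle at $gy_0$ between $y_0$ and $gy$ is at least $\pi/2$. Hence the angle
at $gy_0$ between $y$ and $gy$ is at least $\pi/2-\varphi$. By the law of cosines,
\[
K(y,gy)\ge\cosh T\cosh r-\sinh T\sinh r\sin\varphi
\ge\cosh^2r\cosh\ell-\sinh^2r. \qedhere
\]
\end{proof}

For the rest of the section, $G$ acts on $Y$ and satisfies (H1) with
$\eps\le1$. We fix nonempty finite sets $P,Q\subset Y$ and put
\[
M:=\max\{K(p,q)\mid p\in P,\ q\in Q\}.
\]
Looking at points which are as far apart as possible is also the starting point
of \cite{Del,Bow}. What we add is an analysis of the case of near equality.

\begin{lemma}\label{cross}
Let $n$ be the midpoint of $p,p'\in P$ and $n'$ the midpoint of $q,q'\in Q$.
Put $u:=\cosh(d(p,p')/2)$ and $v:=\cosh(d(q,q')/2)$. Then
\[
K(n,y)\le \frac Mu\quad\text{for all }y\in Q,\qquad\text{and}\qquad
1\le K(n,n')\le\frac{M}{uv}.
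\]
\end{lemma}

\begin{proof}
The first bound is \eqref{mid}. The second follows from the first by applying
\eqref{mid} to $[q,q']$.
\end{proof}

We say that $g\neq1$ \emph{matches} the pair $(p,q)\in P\times Q$ if $gp\in P$
and $gq\in Q$. In this case we use Lemma \ref{cross} with $p'=gp$ and $q'=gq$,
and we call $u,v,n,n'$ the \emph{data} of the match.

The following proposition is the heart of the argument. It says that a matched
pair of almost maximal distance behaves like a side of a regular ideal square
with vertices $p,q,gp,gq$. The symbol $o(1)$ denotes a quantity whose modulus is
bounded by a function of $\eps+\delta$ alone, tending to $0$ with $\eps+\delta$.
In particular, these bounds do not depend on $G$, $Y$, $P$ or $Q$.

\begin{proposition}\label{square}
Let $0\le\delta\le1/4$, let $(p,q)\in P\times Q$ satisfy
$K(p,q)\ge(1-\delta)M$, and let $g$ match $(p,q)$ with data $u,v,n,n'$. Then
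\begin{itemize}
\item[(a)] $uv=(1+o(1))\,M$,
\item[(b)] $K(gp,q)=(1+o(1))\,M$,
\item[(c)] $K(n,gn)\le3+o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $K(p,gp)=2u^2-1$ and $K(q,gq)=2v^2-1$. By (H1), $u^2$ and $v^2$ are at
least $3/2$. Lemma \ref{cross} gives $M\ge uv\ge3/2$. Thus $K(p,q)>1$ and
$p\neq q$.

As $z$ runs from $p$ to $q$, the coefficient $\alpha$ goes from $1$ to $0$ and
$\beta$ goes from $0$ to $1$. We can therefore choose $z\in[p,q]$ with
\[
\alpha u=\beta v=:t .
\]
The point $gz$ lies on $[gp,gq]$ and has the same coefficients. Applying
\eqref{convex} in both variables, we obtain
\[
K(z,gz)\le\alpha^2(2u^2-1)+\beta^2(2v^2-1)+\alpha\beta\big(K(p,gq)+K(gp,q)\big).
\]
Put $\sigma:=\alpha\beta M$. By \eqref{norm} we have $2\alpha\beta K(p,q)\le1$,
so $2\sigma\le1/(1-\delta)$. Now use (H1), the identity \eqref{norm} and
$2\alpha^2u^2+2\beta^2v^2=4\alpha\beta uv$. This gives
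\begin{align*}
4-\eps\ \le\ K(z,gz)+1\
&\le\ \sigma\left(4\,\frac{uv}{M}+2\,\frac{K(p,q)}{M}+\frac{K(p,gq)}{M}
+\frac{K(gp,q)}{M}\right)\\
&\le\ 8\sigma\ \le\ \frac4{1-\delta},
\end{align*}
since each of the four fractions in the bracket is at most $1$.

The two ends of this chain differ by $o(1)$. Hence each of the four fractions is
$1+o(1)$, which proves (a) and (b). Moreover,
\[
K(z,gz)=3+o(1),\qquad \sigma=\tfrac12+o(1),\qquad
t^2=\sigma\,\frac{uv}{M}=\tfrac12+o(1).
\]

\smallskip

To prove (c), let $m$ be the midpoint of $[z,gz]$, and let
$w:=\cosh(d(z,gz)/2)=\sqrt2+o(1)$. We have $K(p,n)=K(gp,n)=u$. By Lemma
\ref{cross}, $K(q,n)$ and $K(gq,n)$ are at most $M/u$. By \eqref{convex}, both
$K(z,n)$ and $K(gz,n)$ are therefore at most
\[
\alpha u+\beta\,\frac Mu=t\left(1+\frac{M}{uv}\right)=\sqrt2+o(1).
\]
Now \eqref{mid} yields $K(m,n)\le(\sqrt2+o(1))/w=1+o(1)$, that is,
$d(m,n)=o(1)$. Finally,
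\[
d(m,gm)\le d(m,gz)+d(gz,gm)=d(z,gz).
\]
Hence $d(n,gn)\le d(z,gz)+o(1)$, and (c) follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{criterion}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The plan is to produce two adjacent squares and to show that they would have to
share their centre. Fix $c>0$. We assume (H1) and (H2) and derive a contradiction
for small $\eps$ from the existence of nonempty finite sets $A,B\subset G$
without a unique product.

Choose $o\in Y$ and put $P:=A^{-1}o$ and $Q:=Bo$. If $ab=a'b'$ with $a'\neq a$,
then $g:=a'^{-1}a=b'b^{-1}$ matches the pair $(a^{-1}o,bo)$. Hence every pair in
$P\times Q$ is matched by some element.

\smallskip

Choose $(p,q)$ with $K(p,q)=M$, and let $g$ match it with data $u,v,n,n'$.
Proposition \ref{square} applies with $\delta=0$. By part (b), it also applies to
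the pair $(gp,q)$, with a value of $\delta$ which tends to $0$ with $\eps$. Let
$h$ match $(gp,q)$ with data $u_1,v_1,n_1,n_1'$. Thus $n_1$ is the midpoint of
$[gp,hgp]$ and $n_1'$ is the midpoint of $[q,hq]$. From here on, $o(1)$ refers to
$\eps\to0$.

By Lemma \ref{cross} and part (a), both $K(n,n')$ and $K(n_1,n_1')$ are $1+o(1)$.
We may also combine a diagonal of the first square with a diagonal of the second:
\[
K(n,n_1')\,K(n_1,n')\le\frac{M}{uv_1}\cdot\frac{M}{u_1v}
=\frac{M}{uv}\cdot\frac{M}{u_1v_1}=1+o(1).
\]
Both factors on the left are at least $1$. It follows that
\begin{equation}\label{centre}
\text{the four points $n,n',n_1,n_1'$ are at mutual distances $o(1)$.}
\end{equation}

By part (c) for the two matches and by \eqref{centre}, both $K(n,gn)$ and
$K(n,hn)$ are at most $3+o(1)$. For small $\eps$ this is at most $3+c$, so (H2)
leaves two possibilities.

\smallskip

\textit{Case 1: $h=g$.} Then $n_1$ is the midpoint of $[gp,g^2p]$, so $n_1=gn$.
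By \eqref{centre}, $g$ moves $n$ by $o(1)$. This contradicts (H1).

\smallskip

\textit{Case 2: $h=g^{-1}$.} Then $n_1'$ is the midpoint of $[q,g^{-1}q]$, so
$n_1'=g^{-1}n'$. By \eqref{centre}, $g^{-1}$ moves $n'$ by $o(1)$, again
contradicting (H1). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We build a complex whose relations say precisely that a certain finite set has no
extreme point. We then check that it satisfies (H1) and (H2).

\medskip

Let $k\ge5$. Since free groups are residually finite, there is a finite group $J$
with generators $s,t$ such that no nontrivial reduced word of length less than
$k$ in $s,t$ equals $1$ in $J$. Its Cayley graph $\Gamma$, with edges $\{j,js\}$
and $\{j,jt\}$, has girth at least $k$.

Let $X$ be the square complex with two vertices $v_0,v_1$, with one edge $e_j$
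from $v_0$ to $v_1$ for each $j\in J$, and with one square $S_j$ for each
$j\in J$, attached along
\begin{equation}\label{relation}
e_j\,e_{jt}^{-1}\,e_j\,e_{js}^{-1}.
\end{equation}
At each of the two vertices, the corners of $S_j$ join $e_j$ to $e_{js}$ and to
$e_{jt}$. So both vertex links are copies of $\Gamma$.

We give every square the metric of a regular hyperbolic square with angles
$\theta:=2\pi/k$. Cycles in the vertex links then have length at least $2\pi$.
By the link condition and the Cartan--Hadamard theorem
\cite[Chapters II.4 and II.5]{BH}, $X$ is locally $\CAT$ and its universal cover
$Y$ is $\CAT$. The squares of $Y$ are convex subsets. The group
$G:=\pi_1(X,v_0)$ acts freely, properly and cocompactly on $Y$, so every $g\neq1$
translates an axis by some $\ell(g)=\min_y d(y,gy)>0$ \cite[Chapter II.6]{BH}.

\begin{lemma}\label{notdiffuse}
The group $G$ is not diffuse.
\end{lemma}

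\begin{proof}
Let $x_j\in G$ be the class of the loop $e_1e_j^{-1}$, where $1$ is the identity
of $J$. By \eqref{relation},
\[
g_j:=x_j^{-1}x_{js}=[e_je_{js}^{-1}]=[e_{jt}e_j^{-1}]=x_{jt}^{-1}x_j .
\]
The loop $e_je_{js}^{-1}$ lifts to two adjacent sides of a square of $Y$, so
$g_j\neq1$. Since $x_jg_j=x_{js}$ and $x_jg_j^{-1}=x_{jt}$, the finite set
$\{x_j\mid j\in J\}$ has no extreme point.
\end{proof}

The lifts of $e_j$ and $S_j$ are said to have \emph{type} $j$. A square of type
$j$ has two opposite sides of type $j$, and its other sides have the types $js$
and $jt$. Its \emph{core} is the segment joining the midpoints of the two sides
of type $j$.

The two midlines cut a regular square into four Lambert quadrilaterals with acute
angle $\theta$. Hence the length $\ell_0$ of a core, which is also the distance
between opposite sides, satisfies $\sinh^2(\ell_0/2)=\cos\theta$. Equivalently,
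\begin{equation}\label{mu}
\mu:=\cosh\ell_0=1+2\cos\theta\ \longrightarrow\ 3\qquad(k\to\infty).
\end{equation}

Every edge of type $j$ in $Y$ lies in exactly two squares of type $j$, and their
cores meet it orthogonally at its midpoint. So the cores fit together to geodesic
lines, which we call \emph{core lines}. Exactly one core line passes through the
midpoint of each edge.

\begin{lemma}\label{lengths}
If $k$ is large enough, every $g\neq1$ either translates a core line by $\ell_0$
or satisfies $\cosh\ell(g)\ge4$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an axis of $g$. Suppose first that $\gamma$ contains a vertex.
Then $\ell(g)$ is a distance between two distinct vertices. It is thus at least
the distance, in the regular square, from a vertex to the sides not containing
it. This distance tends to infinity with $k$, because the square converges to an
ideal one.

Suppose now that $\gamma$ contains no vertex. Then it meets edges transversally
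and is a concatenation of \emph{crossings}, each of which joins two different
sides of a square. A crossing between adjacent sides is called a \emph{turn}
about their common vertex. Let $N\ge1$ be the number of crossings in one period
of $g$.

\smallskip

\textit{Case 1: $N=1$.} Then some square has two sides $E$ and $gE$. They have the
same type, so their midpoints are the endpoints of the core. Thus $g$ preserves
the core line through these midpoints and moves one of its points by $\ell_0$.
Having no fixed point, it translates this line by $\ell_0$.

\smallskip

\textit{Case 2: $N\ge2$.} The axis is unbounded, so its crossings are not all
turns about a single vertex. Hence there are two consecutive crossings which are
not turns about the same vertex. Their total length is at most $\ell(g)$.

Unfold the two squares into the hyperbolic plane. We obtain a regular square $S$,
its mirror image in a side $E_1$, and a straight segment. This segment runs from a
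side $E_0\neq E_1$ of $S$ to the mirror image of a side $F\neq E_1$ of $S$. By the
choice of the crossings, $E_0=F$ is possible only if this side is opposite to
$E_1$.

Let $\nu_0,\nu_1,\nu_F$ be the inner unit normals of $E_0,E_1,F$ in the
hyperboloid model. The product of two such normals is $-\cos\theta$ for adjacent
sides and $-\mu$ for opposite sides. The mirror image of $F$ has the normal
$\nu_F-2\langle\nu_F,\nu_1\rangle\nu_1$. The modulus of its product with $\nu_0$
equals
\[
\begin{array}{ll}
2\mu^2-1 & \text{if $E_0=F$ is opposite to $E_1$,}\\[2pt]
\mu+2\cos^2\theta & \text{if $E_0$ and $F$ are the two sides adjacent to $E_1$,}\\[2pt]
(1+2\mu)\cos\theta & \text{if exactly one of $E_0,F$ is opposite to $E_1$.}
\end{array}
\]
As $k\to\infty$ these numbers tend to $17$, $5$ and $7$. When such a number
exceeds $1$, it is the hyperbolic cosine of the distance between the two lines
concerned. Thus $\cosh\ell(g)\ge4$ for large $k$.
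\end{proof}

\begin{lemma}\label{apart}
Distinct core lines are at distance at least $\ell_0/2$.
\end{lemma}

\begin{proof}
In a regular square, each midline is at distance $\ell_0/2$ from the two sides
which it does not meet. Let $x$ lie on the core of a square $S$. Among the two
sides met by this core, let $E$ be one closest to $x$, and let $m$ be its
midpoint. The other three sides of $S$ are at distance at least $\ell_0/2$ from
$x$.

Consider a geodesic of length less than $\ell_0/2$ which starts at $x$ and ends on
a core line. If it stays in $S$, it ends on the core of $S$. Otherwise it leaves
$S$ through a point $x'\in E$ and enters another square $S'$ containing $E$. The
core of $S$ is orthogonal to $E$, so $d(m,x')\le d(x,x')$. The rest of the
geodesic therefore stays at distance less than $\ell_0/2$ from $m$.

It follows that the geodesic meets no other side of $S'$, and so ends on the core
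of $S'$. This core is then at distance less than $\ell_0/2$ from $E$, and hence
ends at $m$. In both situations the geodesic ends on the core line of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps$ be given by Theorem \ref{criterion} for $c=1/10$. We may assume
$\eps\le1/100$. By \eqref{mu}, we can choose $k$ so large that $\mu\ge3-\eps$ and
that Lemma \ref{lengths} holds. Then $\cosh\ell(g)\ge\mu$ for all $g\ne1$, which
is (H1).

To check (H2), let $g\neq1$ and $K(y,gy)\le3.1$. By Lemma \ref{lengths}, $g$
translates a core line by $\ell_0$. By Lemma \ref{offaxis}, the distance $r$ from
$y$ to this line satisfies
\[
\sinh^2r\le\frac{3.1-\mu}{\mu-1}\le\frac{0.11}{1.99},
\]
so $r<1/4$. If also $h\neq1$ and $K(y,hy)\le3.1$, the core lines of $g$ and $h$
are at distance less than $1/2$. Since $\mu\ge 2.99$, we have $\ell_0/2>1/2$, and
the two lines coincide by Lemma \ref{apart}. Thus $g$ and $h$ translate the same
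line by the same length. As the action is free, $h\in\{g,g^{-1}\}$.

By Theorem \ref{criterion}, $G$ has the unique product property. By Lemma
\ref{notdiffuse}, it is not diffuse.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{amenable}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Locally indicable groups are left-orderable \cite{BuH}, and amenable diffuse
groups are locally indicable \cite{LW}. In view of \eqref{chain}, it remains to
show that an amenable group $G$ with the unique product property is diffuse.

The idea is to remove the points of a F{\o}lner set one at a time. Unique products
allow us to do so at points of nonnegative curvature, and the total curvature is a
boundary term. On the other hand, each translate of a set without extreme points
contributes positive curvature. Deleting vertices of small degree is a familiar
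device in graph theory. The comparison of the two counts resembles the proof of the
second result of \cite{KLPS}.

\medskip

Suppose that the nonempty finite set $D\subset G$ has no extreme point. The group
$G$ is torsion-free, since a nontrivial finite subgroup $H$ has no unique product
in $HH$. So we can choose $g_1,\dots,g_n\neq1$ such that the $2n$ elements
$g_i^{\pm1}$ are distinct and every link $\lk_D(a)$, $a\in D$, contains one of the
pairs $\{g_i,g_i^{-1}\}$.

Let $S:=\{g_1^{\pm1},\dots,g_n^{\pm1}\}$. Give both $g_i$ and $g_i^{-1}$ the
weight $2^i$, and put $W:=\sum_{i=1}^n2^i$. Then $S$ has total weight $2W$. For a
finite set $A\subset G$ and $a\in A$, let $\deg_A(a)$ be the weight of
$S\cap\lk_A(a)$, and define the \emph{curvature}
\[
\kappa_A(a):=W-\deg_A(a)\in\Z .
\]
A sum $\sum_i\tau_i2^i$ with $\tau_i\in\{-1,0,1\}$ vanishes only if all $\tau_i$
do. Hence
\begin{equation}\label{flat}
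\kappa_A(a)=0\quad\Longrightarrow\quad
\text{$\lk_A(a)$ contains exactly one of $g_i,g_i^{-1}$ for every $i$.}
\end{equation}
Further, let
\[
\chi(A):=W|A|-\frac12\sum_{a\in A}\deg_A(a)
=\frac12\sum_{a\in A}\big(2W-\deg_A(a)\big)\ \ge\ 0 .
\]
Since the weights are symmetric,
\begin{equation}\label{gauss}
\chi(A)-\chi(A\setminus\{a\})=\kappa_A(a).
\end{equation}

Fix $0<\eta<1/(2W|D|)$. By F{\o}lner's criterion there is a nonempty finite
$F\subset G$ such that all but at most $\eta|F|$ points $x\in F$ satisfy
$x(S\cup D)\subset F$. Then $\chi(F)\le W\eta|F|$, and so
\begin{equation}\label{folner}
\chi(F)<\frac{|F|}{2|D|},\qquad
\#\{x\in G\mid xD\subset F\}\ge\frac{|F|}2 .
\end{equation}

\begin{lemma}\label{peel}
Every nonempty finite set $A\subset G$ contains a point $a$ with
$\kappa_A(a)\ge0$.
\end{lemma}

\begin{proof}
Starting from $F$, delete points of positive curvature one at a time for as long as
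possible, the curvature being computed in the current set. By \eqref{gauss}, each
deletion lowers $\chi$ by at least $1$. Since $0\le\chi$ and $\chi(F)<|F|$, the
process stops at a nonempty set $C$. This set satisfies $\deg_C(c)\ge W$ for all
$c\in C$.

Suppose that $\deg_A(a)>W$ for all $a\in A$. Then $\deg_A(a)+\deg_C(c)>2W$ for all
$a\in A$ and $c\in C$, so $\lk_A(a)$ and $\lk_C(c)$ always share an element of
$S$. This contradicts Proposition \ref{link}.
\end{proof}

By Lemma \ref{peel}, we can enumerate $F=\{a_1,a_2,\dots\}$ in such a way that, with
$F_j:=\{a_j,a_{j+1},\dots\}$,
\[
\kappa_j:=\kappa_{F_j}(a_j)\ge0\quad\text{for all }j.
\]
By \eqref{gauss}, $\sum_j\kappa_j=\chi(F)$. Hence at most $\chi(F)$ indices have
$\kappa_j\neq0$.

Now let $xD\subset F$, and let $a_j$ be the first point of $xD$ in the enumeration.
Then $xD\subset F_j$, so $\lk_{F_j}(a_j)$ contains a pair $\{g_i,g_i^{-1}\}$. By
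\eqref{flat}, $\kappa_j\neq0$. A given point $a_j$ lies in $xD$ for exactly $|D|$
elements $x$. Therefore
\[
\#\{x\in G\mid xD\subset F\}\le|D|\,\chi(F),
\]
which contradicts \eqref{folner}. Thus $G$ is diffuse. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{small}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Call the two relators $r_+$ and $r_-$, according to the sign of the exponents of
$x$. Both have length $n(n+3)/2$.

Each word $y^{\sigma}x^{i}y^{\sigma}$ with $\sigma=\pm1$ and $1\le|i|\le n$ occurs
exactly once among the four cyclic words $r_+^{\pm1},r_-^{\pm1}$. Hence no relator
is a proper power, and a piece contains at most one letter $y^{\pm1}$. The length
of a piece is therefore at most
\[
2n+1<2(n+3)\le\lambda\,\frac{n(n+3)}2 ,
\]
and the presentation satisfies $C'(\lambda)$.

We use two classical facts on $C'(1/8)$ presentations
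\cite[Sections V.4 and V.10]{LS}. A nonempty reduced word representing $1$ contains
more than half of a cyclic conjugate of a relator or of its inverse. If no relator
is a proper power, the group is torsion-free. Thus $G$ is torsion-free and
$x,y\neq1$ in $G$.

\smallskip

Let $A$ and $C$ be the sets of elements of $G$ represented by the initial subwords
of $r_+$ and of $r_-$, respectively. They are the vertex sets of two closed paths
in the Cayley graph. If such a path enters a vertex by the letter $\xi$ and leaves
it by the letter $\zeta$, then the link of this vertex contains $\xi^{-1}$ and
$\zeta$.

In the cyclic word $r_+$ the pairs of consecutive letters are $yx$, $xx$ and $xy$.
So every link in $A$ contains one of the sets
\[
\{y^{-1},x\},\qquad\{x^{-1},x\},\qquad\{x^{-1},y\}.
\]
In $r_-$ the pairs are $yx^{-1}$, $x^{-1}x^{-1}$ and $x^{-1}y$. So every link in
$C$ contains one of the sets
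\[
\{y^{-1},x^{-1}\},\qquad\{x,x^{-1}\},\qquad\{x,y\}.
\]
Each set in the first list meets each set in the second. By Proposition \ref{link},
$G$ does not have the unique product property. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further Remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The groups of Theorem \ref{main} are not left-orderable, yet their group rings over
any field have no zero divisors and, by \cite{Str}, only trivial units. Their
minimal displacement tends to $2\log(1+\sqrt2)$ as $k\to\infty$. So, for actions on
$\CAT$ spaces, no smaller displacement bound can guarantee diffuseness. Several
questions suggest themselves:

\begin{itemize}
\item Can hypothesis (H2) be dropped from Theorem \ref{criterion}, and how large
can $\eps$ be taken?

\item Is there a closed hyperbolic $3$-manifold whose fundamental group has unique
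products without being diffuse?

\item Do the group rings of the groups in Theorem \ref{small} contain nontrivial
units?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Bow} B.~H.~Bowditch, \emph{A variation on the unique product property},
J. London Math. Soc. (2) \textbf{62} (2000), 813--826.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, Berlin, 1999.

\bibitem{BuH} R.~G.~Burns and V.~W.~D.~Hale, \emph{A note on group rings of certain
torsion-free groups}, Canad. Math. Bull. \textbf{15} (1972), 441--445.

\bibitem{Del} T.~Delzant, \emph{Sur l'anneau d'un groupe hyperbolique},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{324} (1997), 381--384.

\bibitem{Gar} G.~Gardam, \emph{A counterexample to the unit conjecture for group
rings}, Ann. of Math. (2) \textbf{194} (2021), 967--979.

\bibitem{Hig} G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc.
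(2) \textbf{46} (1940), 231--248.

\bibitem{Kou} E.~I.~Khukhro and V.~D.~Mazurov (eds.), \emph{Unsolved problems in
group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{KR} S.~Kionke and J.~Raimbault, \emph{On geometric aspects of diffuse
groups}, with an appendix by N.~Dunfield, Doc. Math. \textbf{21} (2016), 873--915.

\bibitem{KLPS} S.~Klassert, D.~Lenz, N.~Peyerimhoff and P.~Stollmann,
\emph{Elliptic operators on planar graphs: Unique continuation for eigenfunctions
and nonpositive curvature}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1549--1559.

\bibitem{LW} P.~Linnell and D.~Witte Morris, \emph{Amenable groups with a locally
invariant order are locally indicable}, Groups Geom. Dyn. \textbf{8} (2014),
467--478.

\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory},
Springer, Berlin, 1977.

\bibitem{Nav} A.~Navas, \emph{Group actions on 1-manifolds: a list of very concrete
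open questions}, Proceedings of the International Congress of Mathematicians, Rio
de Janeiro, 2018.

\bibitem{Pro} S.~D.~Promislow, \emph{A simple example of a torsion-free, non unique
product group}, Bull. London Math. Soc. \textbf{20} (1988), 302--304.

\bibitem{RS} E.~Rips and Y.~Segev, \emph{Torsion-free group without unique product
property}, J. Algebra \textbf{108} (1987), 116--126.

\bibitem{Ste} M.~Steenbock, \emph{Rips--Segev torsion-free groups without the unique
product property}, J. Algebra \textbf{438} (2015), 337--378.

\bibitem{Str} A.~Strojnowski, \emph{A note on u.p. groups}, Comm. Algebra \textbf{8}
(1980), 231--234.

\end{thebibliography}

\end{document}
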